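\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\KK}{\mathbb{K}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\rk}{\mathbf{R}}
\newcommand{\brk}{\underline{\mathbf{R}}}
\newcommand{\ark}{\widetilde{\mathbf{R}}}
\newcommand{\tH}{\widehat{H}}
\renewcommand{\det}{\operatorname{det}}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Perm}{Perm}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[The rank of the determinant in positive characteristic]{The Rank of the Determinant Tensor is Uniformly Exponential in Positive Characteristic}
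\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $n\times n$ determinant tensor has rank at most $2^{9n+2p}$ over every field of characteristic $p>0$. Hence its rank and border rank are $2^{\Theta(n)}$, with absolute constants, whenever $p\le 2n$. For $n<p\le 2n$ the same holds for the Waring rank of the determinant polynomial. We also prove that the asymptotic rank of the determinant tensor is at most $32^n$, for all $n$ and all $p>0$. The proof combines the Tate cohomology of $\ZZ/p$ with the Koszul complex of $p$ quadrics in $2p$ variables.
\end{abstract}

\maketitle

\section{Introduction}

Let $T\in V_1\otimes\cdots\otimes V_d$ be a tensor over a field $\KK$. Its \emph{rank} $\rk(T)$ is the least number of tensors $v_1\otimes\cdots\otimes v_d$ with sum $T$. Its \emph{border rank} $\brk(T)$ is the least $r$ for which $T$ lies in the Zariski closure, over $\overline{\KK}$, of the tensors of rank at most $r$. Its \emph{asymptotic rank} is $\ark(T)=\lim_{m\to\infty}\rk(T^{\boxtimes m})^{1/m}$, where $\boxtimes$ is the Kronecker product. For a form $F$ of degree $d$, the \emph{Waring rank} $\rk_S(F)$ is the least number of $d$-th powers of linear forms whose span contains $F$.

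We study the growth of these invariants for the determinant tensor
\[
\det_n=\sum_{\sigma\in\mathfrak{S}_n}\sgn(\sigma)\,e_{\sigma(1)}\otimes\cdots\otimes e_{\sigma(n)}\in(\KK^n)^{\otimes n}
\]
and for the determinant polynomial $\Det_n$. The permanent tensor has rank less than $2^n$ by Ryser's formula \cite{Ryser}. The basic problem is whether the determinant also has a formula with only $C^n$ terms, for a constant $C$. See \cite{CGLV,Pratt} for the role of the determinant and its Kronecker powers in complexity theory.

We recall what is known. Over $\CC$, Han--Ju--Kim proved that $\rk(\det_4)=\brk(\det_4)=12$ \cite{RKF,HJK}. In characteristic zero one has
\[
\frac{n^{n-1}}{(n-1)!}\le\brk(\det_n)\le\rk(\det_n)\le \mathcal{B}_n-2^{n-1}+n+1,
\]
where $\mathcal{B}_n$ is the Bell number. The lower bound, which is $e^{n-o(n)}$, is from \cite{RKF}. The upper bound, which is $n^{n-o(n)}$, is due to Ju--Choi--Kim \cite{JCK} and refines the formula of Houston--Goucher--Johnston \cite{HGJ}. As noted in \cite[Section 4]{RKF}, the first bound is polynomial in $2^n$ and the second is not. The Waring rank has a gap of the same kind, between $4^{n-o(n)}$ and $n^{n-o(n)}$ \cite{LT,JT,JCK}.

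In characteristic $p$, some terms of the formula of \cite{HGJ} vanish. For fixed $p$, the resulting bounds in \cite{HGJ,JCK} are $p^{n+o(n)}$, so the base of the exponential grows with $p$. For $p>n/2$ no term vanishes, and the bounds are again $n^{n-o(n)}$.

We show that the base can be taken to be an absolute constant.

\begin{thm}\label{ThmMain}
Over any field of characteristic $p>0$, we have $\rk(\det_n)\le 2^{9n+2p}$ for all $n\ge1$. In particular, if $p\le 2n$, then
\[
\binom{n}{\lfloor n/2\rfloor}\le\brk(\det_n)\le\rk(\det_n)\le 2^{13n}.
\]
\end{thm}

For Kronecker powers the factor depending on $p$ is paid only once. So for the asymptotic rank no relation between $n$ and $p$ is needed.

\begin{thm}\label{ThmAsym}
Over any field of characteristic $p>0$, we have $\rk(\det_n^{\boxtimes m})\le 2^{5nm+2p}$ for all $n\ge 1$ and all even $m\ge2$. Consequently,
\[
\binom{n}{\lfloor n/2\rfloor}\le\ark(\det_n)\le 32^n .
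\]
\end{thm}

For every $n$, Theorem \ref{ThmMain} covers some primes $p>n$, by Bertrand's postulate. For these primes $n!$ is invertible, and the Waring rank of $\Det_n$ turns out to be polynomial in its partial derivative lower bound.

\begin{cor}\label{CorWaring}
Over any field of characteristic $p$ with $n<p\le 2n$, we have
\[
\binom{n}{\lfloor n/2\rfloor}^2\le\rk_S(\Det_n)\le 2^{14n}.
\]
\end{cor}

All three upper bounds come from one bound for iterated wedge products (Theorem \ref{ThmWedge}). The constants are not optimized. We do not settle the problem in characteristic zero, where our argument gives no upper bound.

The proof has two steps. Let $V$ be the augmentation ideal of $\Fp[\ZZ/p]$. First, modulo norms, permuting the factors of a $\ZZ/p$-invariant tensor in an even tensor power of $V$ multiplies it by the sign of the permutation. This is a known fact: $V$ gives the odd invertible object of the Verlinde category, see \cite{Ostrik,EOV}. It turns any invariant $\omega\in V^{\otimes 2n}$ that is not a norm into a formula for $\det_n$ with $2^n\rk(\omega)$ terms. The obvious such invariant has rank $(p-1)^n$. The second step, which is the new one, produces another of rank $2^{O(n+p)}$, by mapping a dual Koszul complex to a tensor power of the augmentation map. Koszul complexes and group cohomology have long been used together in modular invariant theory, in the study of depth that goes back to Ellingsrud--Skjelbred \cite{ES}.

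In Section \ref{SectPrelim}, we fix notation, recall Tate cohomology, and reduce the rank bounds to an identity for the sign of a permutation. In Section \ref{SectProof}, we construct this identity and prove the theorems. We close with two remarks and a question on characteristic zero.

\section{Preliminaries}\label{SectPrelim}

We use the following notation:
\begin{itemize}
\item $\KK$ : a field of characteristic $p>0$;
\item $[k]=\{1,\dots,k\}$;
\item $\mathfrak{S}_k$ : the symmetric group, acting on $k$-th tensor powers by
\[
(v_1\otimes\cdots\otimes v_k)\cdot\pi=v_{\pi(1)}\otimes\cdots\otimes v_{\pi(k)};
\]
\item $e_S=e_{i_1}\wedge\cdots\wedge e_{i_k}$ for $S=\{i_1<\cdots<i_k\}$;
\item $\langle c,S\rangle=(-1)^{\#\{b\in S\,:\,b<c\}}$ for $c\in[k]$ and $S\subset[k]$;
\item $G$ : the cyclic group of order $p$, with generator $g$;
\item $\nu=1+g+\cdots+g^{p-1}$ : the norm element of $\Fp[G]$.
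\end{itemize}
A \emph{$G$-module} is a finite dimensional representation of $G$ over $\Fp$. The group acts diagonally on tensor products and trivially on $\Fp$.

\subsection{Wedge Product Tensors}

\begin{dfn}[Wedge product tensor]
Let $k_1,\dots,k_d$ be positive integers with sum $N$. The \emph{wedge product tensor} $\mu_{k_1,\dots,k_d}$ is the multilinear form on $\Lambda^{k_1}\KK^N\times\cdots\times\Lambda^{k_d}\KK^N$ defined by
\[
\alpha_1\wedge\cdots\wedge\alpha_d=\mu_{k_1,\dots,k_d}(\alpha_1,\dots,\alpha_d)\,e_{[N]}.
\]
\end{dfn}

\begin{rem}\label{RemRestrict}
Regard $\det_n$ as a multilinear form, so that $\det_n=\mu_{1,\dots,1}$. More generally,
\[
\rk(\det_n^{\boxtimes m})\le\rk(\mu_{m,\dots,m}),
\]
where $m$ is repeated $n$ times. Indeed, let $\iota_1,\dots,\iota_m:\KK^n\to\KK^{nm}$ be the inclusions of the $m$ direct summands. In each of the $n$ arguments of $\mu_{m,\dots,m}$, substitute the linear map $v_1\otimes\cdots\otimes v_m\mapsto\iota_1v_1\wedge\cdots\wedge\iota_mv_m$. After a fixed reordering of the $nm$ vectors, their wedge product is a product of $m$ determinants. So the resulting form is $\pm\det_n^{\boxtimes m}$.
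\end{rem}

\begin{rem}\label{RemLower}
The lower bounds in the introduction are standard \cite{Derksen,LT} and hold over every field. Put $h=\lfloor n/2\rfloor$. The flattening of $\det_n$ along its first $h$ factors is induced by the perfect pairing $\Lambda^h\KK^n\times\Lambda^{n-h}\KK^n\to\KK$, so it has rank $\binom nh$. Flattening ranks bound the border rank from below and are multiplicative under $\boxtimes$. Hence $\brk(\det_n)$ and $\ark(\det_n)$ are at least $\binom nh$. The partial derivatives of $\Det_n$ of order $h$ span the space of minors of size $n-h$, which gives $\rk_S(\Det_n)\ge\binom nh^2$.
\end{rem}

\subsection{Tate Cohomology}

\begin{dfn}[Tate cohomology]
For a $G$-module $E$ and $i\in\ZZ$, put
\[
\tH^i(E)=\begin{cases}E^G/\nu E&\text{if $i$ is even},\\ \ker(\nu|_E)/(g-1)E&\text{if $i$ is odd}.\end{cases}
\]
We write $[\omega]\in\tH^0(E)$ for the class of an invariant $\omega\in E^G$.
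\end{dfn}

We need three standard facts \cite[Chapters III and VI]{Brown}.
\begin{itemize}
\item[(i)] A short exact sequence $0\to E'\to E\to E''\to0$ of $G$-modules gives a long exact sequence
\[
\cdots\to\tH^i(E)\to\tH^i(E'')\to\tH^{i+1}(E')\to\tH^{i+1}(E)\to\cdots,
\]
which is natural in the short exact sequence.
\item[(ii)] If $E$ is free over $\Fp[G]$, then $\tH^i(E)=0$ for all $i$. The tensor product of a free module with any $G$-module is free.
\item[(iii)] $\tH^i(\Fp)=\Fp$ for all $i$, since $g-1$ and $\nu$ both act as zero.
\end{itemize}

\begin{lem}[Dimension shifting]\label{LemShift}
An exact sequence of $G$-modules
\[
0\to L\to C_k\to\cdots\to C_1\to\Fp\to0
\]
determines a map $\delta_C:\tH^{-k}(\Fp)\to\tH^0(L)$, natural for morphisms of such sequences. If $C_1,\dots,C_k$ are free, then $\delta_C$ is an isomorphism.
\end{lem}

\begin{proof}
Put $Z_0=C_0=\Fp$ and $Z_j=\ker(C_j\to C_{j-1})$ for $j\in[k]$, so that $Z_k=L$. Let $\delta_C$ be the composite of the connecting maps of the $k$ sequences $0\to Z_j\to C_j\to Z_{j-1}\to0$. The assertions follow from (i) and (ii).
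\end{proof}

\subsection{Rank Criterion}

\begin{dfn}[Sign decomposition]
Let $M$ be a positive even integer. A \emph{sign decomposition of order $M$ and length $r$} consists of scalars $\gamma_1,\dots,\gamma_r$ and $M\times M$ matrices $A_1,\dots,A_r$ over $\KK$ such that
\begin{equation}\label{eqSign}
\sum_{s=1}^r\gamma_s\prod_{j=1}^{M/2}A_s\bigl(\pi(2j-1),\pi(2j)\bigr)=\sgn(\pi)\qquad\text{for all }\pi\in\mathfrak{S}_M.
\end{equation}
\end{dfn}

Nothing is required in \eqref{eqSign} for sequences of indices with a repetition. Such sequences are removed by Ryser's inclusion--exclusion argument \cite{Ryser}, as follows.

\begin{pro}\label{PropCriterion}
Suppose that $k_1+\cdots+k_d=N$ and that exactly $q$ of the $k_a$ are odd. If there is a sign decomposition of order $N+q$ and length $r$, then $\rk(\mu_{k_1,\dots,k_d})\le 2^Nr$.
\end{pro}

\begin{proof}
Write $\mu=\mu_{k_1,\dots,k_d}$. Let $S_a\subset[N]$ have size $k_a$, and regard $S_a$ also as the word that lists its elements in increasing order. If $S_1,\dots,S_d$ partition $[N]$, then $\mu(e_{S_1},\dots,e_{S_d})$ is the sign of the concatenation $S_1\cdots S_d$. Otherwise it is zero.

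We make each word even. If $k_a$ is even, put $S_a^+=S_a$. If $k_a$ is the $i$-th odd term of $k_1,\dots,k_d$, let $S_a^+$ be $S_a$ followed by the letter $N+i$. Writing $S_a^+=(i_1,\dots,i_{2l})$, set
\[
\ell_{s,a}(S_a)=A_s(i_1,i_2)A_s(i_3,i_4)\cdots A_s(i_{2l-1},i_{2l}).
\]
The word $S_1^+\cdots S_d^+$ is obtained from $S_1\cdots S_d\,(N+1)\cdots(N+q)$ by a permutation of positions that depends only on $k_1,\dots,k_d$. Let $\eta$ be its sign. By \eqref{eqSign}, whenever the $S_a$ partition $[N]$,
\begin{equation}\label{eqOnPartitions}
\mu(e_{S_1},\dots,e_{S_d})=\eta\sum_{s=1}^r\gamma_s\prod_{a=1}^d\ell_{s,a}(S_a).
\end{equation}

For $J\subset[N]$, define a linear form $\ell_{s,a,J}$ on $\Lambda^{k_a}\KK^N$ by sending $e_S$ to $\ell_{s,a}(S)$ if $S\subset J$, and to $0$ otherwise. The sum of $(-1)^{N-|J|}$ over all $J\supset S_1\cup\cdots\cup S_d$ is $1$ if the $S_a$ cover $[N]$, and is $0$ otherwise. Since $\sum_a|S_a|=N$, they cover $[N]$ if and only if they partition it. Together with \eqref{eqOnPartitions}, this gives
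\[
\mu=\eta\sum_{s=1}^r\sum_{J\subset[N]}(-1)^{N-|J|}\gamma_s\;\ell_{s,1,J}\otimes\cdots\otimes\ell_{s,d,J}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{ThmMain} and some remarks}\label{SectProof}

By Proposition \ref{PropCriterion}, we need a short sign decomposition, and it is enough to find one over $\Fp$. In Section \ref{SubSign} we show that an invariant tensor with nonzero Tate class computes the sign. In Section \ref{SubSmall} we find such a tensor of small rank, and in Section \ref{SubConclude} we count terms. We assume that $p$ is odd in Sections \ref{SubSign} and \ref{SubSmall}.

Let $W$ be the regular representation of $G$ over $\Fp$, with basis $w_i$ $(i\in\ZZ/p)$ and $gw_i=w_{i+1}$. Define $\varepsilon:W\to\Fp$ by $\varepsilon(w_i)=1$, and put
\[
V=\ker\varepsilon=(g-1)W .
\]

\subsection{Invariant Tensors and the Sign}\label{SubSign}

Fix $k\ge1$. For $S\subset[k]$, let $W^{\otimes S}$ be the tensor product of copies of $W$ indexed by $S$. For $c\in S$, let $\varepsilon_c:W^{\otimes S}\to W^{\otimes(S\setminus c)}$ apply $\varepsilon$ to the factor $c$. The $k$-th tensor power of the complex $W\xrightarrow{\varepsilon}\Fp$ has terms and differential
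\[
C_j=\bigoplus_{|S|=j}W^{\otimes S},\qquad \partial|_{W^{\otimes S}}=\sum_{c\in S}\langle c,S\rangle\,\varepsilon_c .
\]
Since $\varepsilon$ is onto with kernel $V$, the K\"unneth formula shows that
\begin{equation}\label{eqC}
0\to V^{\otimes k}\to C_k\to\cdots\to C_1\to C_0=\Fp\to0
\end{equation}
is exact. The modules $C_1,\dots,C_k$ are free. By Lemma \ref{LemShift},
\begin{equation}\label{eqDeltaC}
\delta_C:\Fp=\tH^{-k}(\Fp)\longrightarrow\tH^0(V^{\otimes k})\quad\text{is an isomorphism.}
\end{equation}

\begin{lem}\label{LemForm}
There is a nondegenerate $G$-invariant alternating form $\beta$ on $V$.
\end{lem}

\begin{proof}
Let $(\,,\,)$ be the invariant symmetric form on $W$ for which the $w_i$ are orthonormal. The orthogonal complement of $V$ is the line $W^G=\ker(g-1)$. For $v=(g-1)a$ and $v'\in V$, put
\[
\beta(v,v')=\bigl((g+1)a,v'\bigr).
\]
The vector $a$ is unique modulo $W^G$, so $\beta$ is well defined. It is invariant because $G$ is abelian. It is alternating because $\beta(v,v)=(ga,ga)-(a,a)=0$. Suppose that $\beta(v,V)=0$. Then $(g+1)a\in W^G$, that is, $(g+1)v=0$. Thus $v=g^pv=-v$, and $v=0$ since $p$ is odd.
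\end{proof}

For even $k$, define a $G$-invariant linear form on $V^{\otimes k}$ by
\[
B_k(v_1\otimes\cdots\otimes v_k)=\beta(v_1,v_2)\beta(v_3,v_4)\cdots\beta(v_{k-1},v_k).
\]
The next statement is the known fact mentioned in the introduction. We include its proof.

\begin{pro}\label{PropSign}
Let $k\ge2$ be even and let $\omega\in(V^{\otimes k})^G$. Then $B_k(\omega)\ne0$ if and only if $[\omega]\neq0$ in $\tH^0(V^{\otimes k})$. Moreover,
\[
B_k(\omega\cdot\pi)=\sgn(\pi)B_k(\omega)\qquad\text{for all }\pi\in\mathfrak{S}_k .
\]
\end{pro}

\begin{proof}
We have $B_k(\nu u)=pB_k(u)=0$ for all $u\in V^{\otimes k}$. So $B_k$ descends to $\tH^0(V^{\otimes k})$, which is a line by \eqref{eqDeltaC}.

Choose a symplectic basis $a_1,b_1,\dots,a_h,b_h$ of $V$, where $2h=p-1$. The tensor $\kappa=\sum_i(a_i\otimes b_i-b_i\otimes a_i)$ is invariant under the symplectic group of $\beta$, hence under $G$. We have
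\[
B_k(\kappa^{\otimes k/2})=(p-1)^{k/2}\ne0 .
\]
Therefore $[\kappa^{\otimes k/2}]$ spans the line $\tH^0(V^{\otimes k})$, and $B_k$ is injective on this line. This proves the first assertion.

The actions of $\mathfrak{S}_k$ and $G$ commute, so $\mathfrak{S}_k$ acts on the line by a character. The transposition $(1\;2)$ sends $\kappa^{\otimes k/2}$ to its negative. All transpositions are conjugate and they generate $\mathfrak{S}_k$, so the character is $\sgn$. Thus $[\omega\cdot\pi]=\sgn(\pi)[\omega]$, and we apply $B_k$.
\end{proof}

\subsection{Finding an Invariant Tensor of Small Rank}\label{SubSmall}

Let
\[
P=\Fp[x_i,y_i: i\in\ZZ/p],\qquad gx_i=x_{i+1},\quad gy_i=y_{i+1},
\]
and let $P_j\subset P$ be the space of forms of degree $j$ in the $x_i$ and degree $j$ in the $y_i$. For $c\in[p]$, put
\[
f_c=\sum_{i\in\ZZ/p}x_iy_{i+c}\otimes w_i\in P_1\otimes W,\qquad
\theta_c=\sum_{i\in\ZZ/p}x_iy_{i+c}\in P_1 .
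\]
Both are $G$-invariant, and $(\id\otimes\varepsilon)(f_c)=\theta_c$.

\begin{lem}\label{LemRegular}
The quadrics $\theta_1,\dots,\theta_p$ form a regular sequence in $P$.
\end{lem}

\begin{proof}
Homogeneous polynomials of positive degree form a regular sequence if the codimension of their zero set equals their number \cite[Section 2.1]{BH}. So we compute the zero set over $\overline{\mathbb{F}}_p$. Let
\[
R=\overline{\mathbb{F}}_p[z]/(z^p-1)=\overline{\mathbb{F}}_p[t]/(t^p),\qquad t=z-1,
\]
and identify a point $(x,y)$ with the pair $X=\sum_ix_iz^{-i}$, $Y=\sum_iy_iz^i$ in $R\times R$. Then $XY=\sum_c\theta_c(x,y)z^c$. Hence the zero set is
\[
\{(X,Y):XY=0\}=\bigcup_{a=0}^p\;t^aR\times t^{p-a}R .
\]
Each of these linear spaces has dimension $p$, so the codimension is $p$.
\end{proof}

The zero set in this proof is a jet scheme of the node; compare \cite{GS}. The following proposition is the main step of the paper.

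\begin{pro}\label{PropKey}
Let $1\le k\le p-1$. There is an invariant $\omega_k\in(V^{\otimes k})^G$ with $[\omega_k]\ne0$ whose rank over $\Fp$ satisfies
\[
\rk(\omega_k)\le\dim P_k=\binom{p+k-1}{k}^2 .
\]
\end{pro}

\begin{proof}
\emph{Step 1: a second exact sequence.}
Consider the Koszul cochain complex of $\theta_1,\dots,\theta_k$. Its $j$-th term is $\bigoplus_{|S|=j}Pe_S$, with $S\subset[k]$, and its differential is
\[
he_S\longmapsto\sum_{c\notin S}\langle c,S\rangle\,\theta_ch\,e_{S\cup c}.
\]
By Lemma \ref{LemRegular}, its cohomology vanishes in all degrees $j<k$ \cite[Section 1.6]{BH}. Each $\theta_c$ has bidegree $(1,1)$. So the subcomplex with terms $\bigoplus_{|S|=j}P_je_S$ is a direct summand, and it has the same vanishing property. It is a complex of $G$-modules, with $G$ fixing each $e_S$, because the $\theta_c$ are invariant. Dualizing it gives an exact sequence of $G$-modules
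\begin{equation}\label{eqD}
0\to L\to D_k\to\cdots\to D_1\to D_0=\Fp\to0,\qquad D_j=\bigoplus_{|S|=j}P_j^*,
\end{equation}
where $L$ is defined as the kernel of $D_k\to D_{k-1}$. For $\lambda\in P_j^*$, define $\theta_c\lambda\in P_{j-1}^*$ by $(\theta_c\lambda)(h)=\lambda(\theta_ch)$. If $\lambda$ lies in the summand indexed by $S$, then for each $c\in S$ its differential has component $\langle c,S\rangle\,\theta_c\lambda$ in the summand indexed by $S\setminus c$, and it has no other components.

\smallskip
\emph{Step 2: a morphism from \eqref{eqD} to \eqref{eqC}.}
For $S\subset[k]$ with $|S|=j$, put
\[
f_S=\sum_{(i_c)\in(\ZZ/p)^S}\Bigl(\prod_{c\in S}x_{i_c}y_{i_c+c}\Bigr)\otimes\bigotimes_{c\in S}w_{i_c}\ \in\ P_j\otimes W^{\otimes S},
\]
with $f_\emptyset=1$. This is the product of the $f_c$ for $c\in S$, so it is $G$-invariant. Hence the map
\[
\Phi_S:P_j^*\to W^{\otimes S},\qquad\Phi_S(\lambda)=(\lambda\otimes\id)(f_S),
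\]
is $G$-equivariant. For $c\in S$ we have $(\id\otimes\varepsilon_c)(f_S)=\theta_cf_{S\setminus c}$, and therefore
\[
\varepsilon_c\bigl(\Phi_S(\lambda)\bigr)=\Phi_{S\setminus c}(\theta_c\lambda).
\]
Thus the $\Phi_S$ define a chain map $D_\bullet\to C_\bullet$, which is the identity in degree $0$. In particular $\Phi=\Phi_{[k]}$ maps $L$ into $V^{\otimes k}$.

\smallskip
\emph{Step 3: the invariant.}
By the naturality in Lemma \ref{LemShift}, the map $\delta_C$ equals the composite
\[
\tH^{-k}(\Fp)\xrightarrow{\ \delta_D\ }\tH^0(L)\xrightarrow{\ \Phi\ }\tH^0(V^{\otimes k}).
\]
Choose $\lambda\in L^G$ representing $\delta_D(1)$, and put $\omega_k=\Phi(\lambda)$. Then $\omega_k\in(V^{\otimes k})^G$, and $[\omega_k]=\delta_C(1)\ne0$ by \eqref{eqDeltaC}.

\smallskip
\emph{Step 4: the rank.}
An element of $P_k$ has degree at most $k<p$ in each variable. So it is zero if it vanishes on $\Fp^{2p}$. Hence the evaluations $\operatorname{ev}_u$ at points $u\in\Fp^{2p}$ span $P_k^*$, and $\lambda$ is a linear combination of at most $\dim P_k$ of them. Each tensor
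\[
\Phi(\operatorname{ev}_u)=f_1(u)\otimes\cdots\otimes f_k(u)\in W^{\otimes k}
\]
has rank at most one. So $\omega_k$ has rank at most $\dim P_k$ in $W^{\otimes k}$. Finally, apply any linear projection of $W$ onto $V$ in every factor. This fixes $\omega_k$ and gives a decomposition inside $V^{\otimes k}$.
\end{proof}

\subsection{The Rank Bounds}\label{SubConclude}

\begin{pro}\label{PropDecomp}
For every prime $p$ and every even $M\ge2$, there is a sign decomposition over $\Fp$ of order $M$ and length at most $2^{4M+2p}$.
\end{pro}

\begin{proof}
If $p=2$, the all-ones matrix gives a decomposition of length one. Let $p$ be odd, and write $M=a(p-1)+k$ with $0\le k<p-1$. Then $k$ is even. With $\omega_0=1$ and $B_0(1)=1$, put
\[
\omega=\omega_{p-1}^{\otimes a}\otimes\omega_k\in(V^{\otimes M})^G .
\]
By Proposition \ref{PropKey},
\[
\rk(\omega)\le\binom{2p-2}{p-1}^{2a}\binom{p+k-1}{k}^2\le 2^{4a(p-1)}\,2^{2(p+k)}\le2^{4M+2p}.
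\]
Every block has even order, so $B_M(\omega)=B_{p-1}(\omega_{p-1})^aB_k(\omega_k)$. This is nonzero by Propositions \ref{PropSign} and \ref{PropKey}.

Write $\omega=\sum_{s=1}^rv_{s,1}\otimes\cdots\otimes v_{s,M}$ with $r=\rk(\omega)$, and put $A_s(i,j)=\beta(v_{s,i},v_{s,j})$. For $\pi\in\mathfrak{S}_M$, Proposition \ref{PropSign} gives
\[
\sum_{s=1}^r\prod_{j=1}^{M/2}A_s\bigl(\pi(2j-1),\pi(2j)\bigr)=B_M(\omega\cdot\pi)=\sgn(\pi)B_M(\omega).
\]
So \eqref{eqSign} holds with $\gamma_s=B_M(\omega)^{-1}$.
\end{proof}

Propositions \ref{PropCriterion} and \ref{PropDecomp} together prove our most general bound.

\begin{thm}\label{ThmWedge}
Let $\KK$ have characteristic $p>0$. Let $k_1,\dots,k_d$ be positive integers with sum $N$, exactly $q$ of which are odd. Then
\[
\rk(\mu_{k_1,\dots,k_d})\le2^{5N+4q+2p}.
\]
\end{thm}

\begin{proof}[Proof of Theorems \ref{ThmMain} and \ref{ThmAsym} and of Corollary \ref{CorWaring}]
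The lower bounds are in Remark \ref{RemLower}. Theorem \ref{ThmWedge} with $N=q=n$ gives $\rk(\det_n)\le2^{9n+2p}$, which is at most $2^{13n}$ if $p\le2n$.

For even $m$, take $N=nm$ and $q=0$, and use Remark \ref{RemRestrict}. This gives $\rk(\det_n^{\boxtimes m})\le2^{5nm+2p}$. Taking $m$-th roots and letting $m\to\infty$, we get $\ark(\det_n)\le2^{5n}$.

Finally, $\Det_n$ is a sum of $\rk(\det_n)$ products of $n$ linear forms. If $p>n$, each product is a linear combination of $2^{n-1}$ powers, by the polarization identity
\[
2^{n-1}n!\,\ell_1\cdots\ell_n=\sum_{\epsilon_2,\dots,\epsilon_n=\pm1}\epsilon_2\cdots\epsilon_n\,(\ell_1+\epsilon_2\ell_2+\cdots+\epsilon_n\ell_n)^n .
\]
Hence $\rk_S(\Det_n)\le2^{n-1}\rk(\det_n)\le2^{14n}$ when $n<p\le2n$.
\end{proof}

\subsection{Final remarks}

Han--Ju--Kim \cite{HJK} ask whether $\rk(\det_n)=\brk(\det_n)$ for all $n$ over $\CC$. We do not answer this. In characteristic $p\le2n$, Theorem \ref{ThmMain} shows that the two ranks are polynomially related, with an absolute exponent.

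\begin{rem}
Theorem \ref{ThmMain} restricts how a superexponential lower bound could be proved over $\CC$. Let $Q$ be a polynomial on $(\CC^n)^{\otimes n}$ with integer coefficients that vanishes on all tensors of rank at most $2^{13n}$. Then $Q(\det_n)$ is divisible by every prime $p\le2n$. Indeed, a decomposition over $\Fp$ lifts to an integer tensor $T\equiv\det_n\pmod p$ of rank at most $2^{13n}$, and $Q(\det_n)\equiv Q(T)=0\pmod p$. So such a lower bound cannot come from an argument that stays valid whenever $n!$ is invertible.
\end{rem}

\begin{rem}
Take $M=2n$, $\pi(2j-1)=j$ and $\pi(2j)=n+\sigma(j)$ in \eqref{eqSign}. Then $\sgn(\pi)$ and $\sgn(\sigma)$ differ by a fixed sign, which we absorb into the $\gamma_s$. Let $H_s$ be the upper right $n\times n$ block of $A_s$, and let $\circ$ denote the entrywise product. Comparing coefficients, we obtain over $\Fp$
\[
\Det_n(X)=\sum_{s=1}^r\gamma_s\Perm_n(H_s\circ X),\qquad
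\Perm_n(X)=\sum_{s=1}^r\gamma_s\Det_n(H_s\circ X),
\]
with $r\le2^{8n+2p}$. (One term of the form $\Perm_n(H\circ X)$ already appears in the formula of \cite{JCK}.) Identities of this length over $\CC$ would need very large coefficients. To see this, scale the entries of each $H_s$ to have absolute value at most $1$, and evaluate the second identity at the all-ones matrix. Hadamard's inequality gives $\sum_s|\gamma_s|\ge n!/n^{n/2}$. Compare the computation of the nuclear norm of $\det_n$ in \cite{Derksen}.
\end{rem}

The Tate cohomology of a finite group vanishes in characteristic zero, so the following question needs a further idea.

\begin{question}
Is there a constant $C$ such that $\brk(\det_n)\le C^n$ over $\CC$ for all $n$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Brown} K. S. Brown, \emph{Cohomology of groups}, Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem{BH} W. Bruns and J. Herzog, \emph{Cohen--Macaulay rings}, revised edition, Cambridge University Press, 1998.

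\bibitem{CGLV} A. Conner, F. Gesmundo, J. M. Landsberg and E. Ventura, \emph{Kronecker powers of tensors and Strassen's laser method}, Comput. Complexity 31 (2022).

\bibitem{Derksen} H. Derksen, \emph{On the nuclear norm and the singular value decomposition of tensors}, Found. Comput. Math. 16 (2016).

\bibitem{ES} G. Ellingsrud and T. Skjelbred, \emph{Profondeur d'anneaux d'invariants en caract\'eristique $p$}, Compositio Math. 41 (1980).

\bibitem{EOV} P. Etingof, V. Ostrik and S. Venkatesh, \emph{Computations in symmetric fusion categories in characteristic $p$}, arXiv:1512.02309.

\bibitem{GS} R. A. Goward and K. E. Smith, \emph{The jet scheme of a monomial scheme}, Comm. Algebra 34 (2006).

\bibitem{RKF} J. I. Han, J.-H. Ju and Y. Kim, \emph{Recursive Koszul flattenings of determinant and permanent tensors}, arXiv:2503.12032.

\bibitem{HJK} J. I. Han, J.-H. Ju and Y. Kim, \emph{The border rank of the $4\times4$ determinant tensor is twelve}, arXiv preprint, October 2025.

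\bibitem{HGJ} R. Houston, A. P. Goucher and N. Johnston, \emph{A new formula for the determinant and bounds on its tensor and Waring ranks}, arXiv:2301.06586.

\bibitem{JT} G. Johns and Z. Teitler, \emph{An improved upper bound for the Waring rank of the determinant}, arXiv:2004.06158.

\bibitem{JCK} J.-H. Ju, H. Choi and T. Kim, \emph{Improved upper bounds for the rank of the determinant tensor via Glynn's formula}, arXiv:2610.18394.

\bibitem{LT} J. M. Landsberg and Z. Teitler, \emph{On the ranks and border ranks of symmetric tensors}, Found. Comput. Math. 10 (2010).

\bibitem{Ostrik} V. Ostrik, \emph{On symmetric fusion categories in positive characteristic}, arXiv:1503.01492.

\bibitem{Pratt} K. Pratt, \emph{Waring rank, parameterized and exact algorithms}, arXiv:1807.06194.

\bibitem{Ryser} H. J. Ryser, \emph{Combinatorial mathematics}, Carus Mathematical Monographs 14, Mathematical Association of America, 1963.

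\end{thebibliography}

\end{document}
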